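\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,esint,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{propA}{Proposition A}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\ii}{\mathrm i}

\begin{document}
\title[The Palais--Smale condition in conformal dimension]{The Palais--Smale condition for mean field and $Q$-curvature problems in conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Palais--Smale condition for the functional associated with
\[
Pu+Q=\kappa\frac{he^{nu}}{\int_M he^{nu}}\quad\mbox{on }M,\qquad\kappa=\int_MQ,
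\]
whenever $\kappa$ is not a positive integer multiple of $(n-1)!\,|\mathbb S^n|$. Here $M$ is a closed manifold of dimension $n=2m$, and $P$ is a self-adjoint operator with leading part $(-\Delta)^m$ whose kernel consists of the constants. This covers the mean field equation on surfaces and the constant $Q$-curvature problem. For the remaining values of $\kappa$ we describe the noncompact Palais--Smale sequences and find all the levels at which they occur. We also treat singular Toda systems on surfaces, and we deduce an existence theorem for data in $H^{-1}$.
\end{abstract}
\maketitle

\section{Introduction and main results}

A min-max construction produces approximate critical points, and some compactness is needed to turn them into a solution. A functional $I$ satisfies the \emph{Palais--Smale condition} $(PS)_c$ if every sequence with $I(u_k)\to c$ and $I'(u_k)\to0$ has a convergent subsequence. In this paper we determine when this holds for the basic variational problems with exponential nonlinearity.

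In the second-order setting, the model is the mean field equation
\begin{equation}\label{MF}
-\Delta u=\rho\Big(\frac{he^u}{\int_Mhe^u}-\frac1{|M|}\Big)
\end{equation}
on a closed surface. By the work of Brezis and Merle \cite{BM}, Li and Shafrir \cite{LS} and Li \cite{Li}, its \emph{solutions} with zero mean form a compact set if $\rho\notin8\pi\N$, where $\N=\{1,2,\dots\}$. No such result was available for Palais--Smale sequences when $\rho>8\pi$. For this reason Struwe and Tarantello \cite{ST}, Ding, Jost, Li and Wang \cite{DJLW} and Djadli \cite{Dj} used Struwe's monotonicity trick, which gives bounded Palais--Smale sequences for almost every $\rho$. Lucia \cite{Lu} proved a deformation lemma that bypasses the Palais--Smale condition, and Morse theory for \eqref{MF} rests on this device, see \cite{Mal2}.

The higher-order analogue of \eqref{MF}, on a closed manifold of dimension $n=2m$, is
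\begin{equation}\label{P}\tag{P}
Pu+Q=\kappa\frac{he^{nu}}{\int_Mhe^{nu}},\qquad\kappa:=\int_MQ.
\end{equation}
If $P$ is the critical GJMS operator, $Q$ is the $Q$-curvature and $h=1$, its solutions give the conformal metrics of constant $Q$-curvature. Set $\Lambda:=(n-1)!\,|\mathbb S^n|$. For $\kappa\notin\Lambda\N$, compactness of solutions was proved by Malchiodi \cite{Mal1} and Druet and Robert \cite{DR} in dimension four, and by Ndiaye \cite{Nd} and Martinazzi \cite{Ma2} in higher dimension. The existence theorems of Djadli and Malchiodi \cite{DM} and Ndiaye \cite{Nd} again go through the monotonicity trick.

To our knowledge, the validity of the Palais--Smale condition for $\kappa>\Lambda$, $\kappa\notin\Lambda\N$, has remained open, even on surfaces. As in Ohtsuka and Suzuki \cite{OS}, who studied the two-dimensional case, one can view a Palais--Smale sequence as a sequence of exact solutions with $h$ replaced by $he^{w_k}$, where $w_k\to0$ in $H^m$. However, the quantization theorems quoted above need coefficients which converge uniformly, and $H^m\not\subset L^\infty$. The difference can be decisive: for the Trudinger--Moser functional $\int e^{u^2}$, Costa and Tintarev \cite{CT} showed that Palais--Smale sequences obey no quantization.

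\medskip
Here we show that the Palais--Smale condition does hold. Our starting point is the argument with which Mancini and Romani \cite[Section 3]{MR} conclude their proof of uniform bounds, and which has its origin in \cite{BM}. The mass of a bubble is \emph{twice} the threshold at which the exponential of a Green potential stops being integrable, so that a bubble cannot coexist with a nontrivial background. This argument compares only integrals and has a margin to spare, so it survives the unbounded factor $e^{w_k}$. We put it in quantitative form and apply it at every scale. It then yields a power decay of the density around each bubble, which leaves no room for mass outside the bubbles.

\medskip
Throughout, $(M,g)$ is a closed connected Riemannian manifold of dimension $n=2m\ge2$, with distance $d$, and we assume:
\begin{enumerate}[H1)]
\item $P$ is a formally self-adjoint differential operator with smooth real coefficients, it differs from $(-\Delta_g)^m$ by lower-order terms, and its kernel consists of the constants;
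\item $Q,h\in C(M)$ and $h>0$.
\end{enumerate}
Problem \eqref{P} is the Euler--Lagrange equation of
\[
I(u):=\frac12\langle Pu,u\rangle+\int_MQu-\frac\kappa n\log\int_Mhe^{nu}
\]
on $X:=\{u\in H^m(M):\int_Mu=0\}$. Let $G$ be the symmetric Green function of $P$ with zero mean. We write
\begin{equation}\label{green}
K(x,y):=n\Lambda\,G(x,y)=2n\log\frac1{d(x,y)}+R(x,y),\qquad R\in C(M\times M).
\end{equation}
This expansion is standard: $G$ is the kernel of a classical pseudodifferential operator with principal symbol $|\xi|^{-n}$, and operators of order less than $-n$ have continuous kernels. The standard bubble on $\R^n$ and its counterpart on $M$ are the probability densities
\[
b(z):=\frac1{|\mathbb S^n|}\Big(\frac2{1+|z|^2}\Big)^n,\qquad
b_{x,\mu}:=\frac{(\mu^2+d(x,\cdot)^2)^{-n}}{\int_M(\mu^2+d(x,y)^2)^{-n}dy}.
\]

We can now state the main results.

\begin{thm}\label{main}
Let $\kappa\notin\Lambda\N$. If $(u_k)_k\subset X$ and $I'(u_k)$ converges in $X^*$, then $(u_k)_k$ has a subsequence which converges in $X$. In particular, $I$ satisfies $(PS)_c$ for every $c\in\R$.
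\end{thm}

\begin{thm}\label{decomp}
Let $\kappa=N\Lambda$ with $N\in\N$. Suppose that $I'(u_k)\to0$ and that $(u_k)_k$ has no convergent subsequence. Then, along a subsequence, there are $x_{k,i}\in M$, $\mu_{k,i}\to0$ and $\tau_{k,i}\to1$, $1\le i\le N$, such that $\sum_i\tau_{k,i}=N$,
\begin{equation}\label{sep}
\frac{d(x_{k,i},x_{k,j})}{\mu_{k,i}+\mu_{k,j}}\to+\infty\quad\mbox{for }i\ne j,
\end{equation}
and
\[
u_k=-GQ+\Lambda\sum_{i=1}^N\tau_{k,i}\,Gb_{x_{k,i},\mu_{k,i}}+o(1)\quad\mbox{in }H^m(M).
\]
\end{thm}

To describe the levels of such sequences, define
\begin{gather*}
\E_0:=\int_{\R^n}b\log b+n\iint_{\R^n\times\R^n}\log|z-y|\,b(z)b(y)\,dz\,dy,\\
\F(x):=\E_0-\log h(x)+n(GQ)(x)-\tfrac12R(x,x).
\end{gather*}

\begin{thm}\label{levels}
The condition $(PS)_c$ fails for $I$ if and only if one of the following holds:
\begin{enumerate}[i)]
\item $\kappa=\Lambda$ and $c=\frac\Lambda n\F(x)-\frac12\int_MQ\,GQ$ for some $x\in M$;
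\item $\kappa=N\Lambda$ for an integer $N\ge2$, and $c\in\R$ is arbitrary.
\end{enumerate}
\end{thm}

\noindent Some comments are in order.
\begin{enumerate}
\item For \eqref{MF} one has $\rho=2\kappa$ and $\Lambda=4\pi$. Thus the Palais--Smale condition holds at all levels exactly when $\rho\notin8\pi\N$.
\item Theorem \ref{main} needs neither a bound on $I(u_k)$ nor the positivity of $P$. It says that $I':X\to X^*$ is a proper map.
\item Theorem \ref{decomp} is an analogue of Struwe's global compactness theorem \cite{St}. Although the coefficients $\tau_{k,i}$ tend to $1$, they can contribute to the limit of the energy, and this is the reason for case ii) of Theorem \ref{levels}. Such coefficients are familiar from the theory of critical points at infinity, see \cite{ABL}.
\item On surfaces we can allow singular sources and systems. Theorem \ref{toda} gives the Palais--Smale condition for the singular Toda system of any simple Lie algebra, when each parameter avoids an explicit discrete set. If the sources are absent or have integer strengths, the condition is $\rho_i\notin4\pi\N$.
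\end{enumerate}

Since a proper map has closed range, existence theorems pass from smooth to rough data. We record the two-dimensional case.

\begin{thm}\label{existence}
Let $M$ be a closed connected orientable surface, $h$ a smooth positive function and $T\in H^{-1}(M)$. If $\kappa:=\langle T,1\rangle\notin4\pi\N$, then the solutions in $X$ of
\begin{equation}\label{rough}
-\Delta u+T=\kappa\frac{he^{2u}}{\int_Mhe^{2u}}
\end{equation}
form a nonempty compact set.
\end{thm}

Section \ref{S2} contains the integral estimates, and Section \ref{S3} the blow-up analysis which proves Theorems \ref{main} and \ref{decomp}. Toda systems are treated in Section \ref{S4}. Theorems \ref{existence} and \ref{levels} are proved in Sections \ref{S5} and \ref{S6}, and Section \ref{S7} points out a question that we do not settle.

\medskip
\noindent\underline{\textbf{Notation:}} A kernel and its integral operator are denoted by the same letter. We write $B_r(x)$ for geodesic balls, and $\xi_B=\fint_B\xi$. Averages are taken only over balls of radius $r\le r_*:=8\operatorname{diam}M$, whose volume is comparable to $r^n$. Tangent spaces are identified with $\R^n$ by orthonormal frames. Constants $c,C>0$ do not depend on $k$ or on the balls considered.

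\section{Integral estimates on balls}\label{S2}

We first rewrite the problem. Set
\[
\tau:=\kappa/\Lambda,\qquad\psi:=\log h-nGQ\in C(M),\qquad v:=n(u+GQ)\in X.
\]
Then
\begin{equation}\label{IJ}
I(u)=\frac\Lambda nJ(v)-\frac12\int_MQ\,GQ,\qquad
J(v):=\frac{\langle Pv,v\rangle}{2n\Lambda}-\tau\log\int_Me^{\psi+v}.
\end{equation}
To each $v\in X$ we attach a density and an error,
\begin{equation}\label{fw}
f:=\tau\frac{e^{\psi+v}}{\int_Me^{\psi+v}},\qquad w:=v-Kf,
\end{equation}
so that $J'(v)=\frac1{n\Lambda}Pw$ in $X^*$. By (H1), $P:X\to X^*$ is an isomorphism. Hence $I'(u_k)$ converges (to zero) if and only if $w_k$ converges (to zero) in $X$. In this section and the next we assume that \emph{$(w_k)_k$ converges in $X$}. Since $H^m\subset W^{1,n}$, Trudinger's inequality shows that $e^{|w_k|}$ is bounded in $L^p(M)$ for every $p<\infty$.

\begin{lem}\label{easy}
If $(f_k)_k$ is bounded in $L^2(M)$, then $(v_k)_k$ is precompact in $X$. This is always the case if $\tau\le0$.
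\end{lem}
\begin{proof}
The first claim holds because $K:L^2\to X$ is compact. If $\tau\le0$, then $f_k\le0$. As $K$ is bounded below, we get $v_k\le w_k+C$. Moreover $\int_Me^{\psi+v_k}\ge c$ by Jensen's inequality. So $|f_k|\le Ce^{w_k}$.
\end{proof}

From now on $\tau>0$. For a ball $B$ we put $\ell_k(B):=\fint_B\log f_k$. By Jensen's inequality,
\begin{equation}\label{jensen}
e^{\ell_k(B_r(x))}\le\fint_{B_r(x)}f_k\le Cr^{-n}.
\end{equation}
The goal of this section is the following result.

\begin{prop}\label{balls}
Let $x\in M$ and $r\le r_*$.
\begin{enumerate}[(a)]
\item If $B'\subset B$ are balls, then $|\ell_k(B')-\ell_k(B)|\le C|B|/|B'|$.
\item If $\int_{B_{2r}(x)}f_k\le\frac1{16}$, then $\fint_{B_r(x)}f_k^2\le Ce^{2\ell_k(B_r(x))}$.
\item If $\int_{B_r(x)}f_k\ge\frac78$, then $e^{\ell_k(B_s(x))}\le Cr\,s^{-n-1}$ for all $s\le r_*$.
\end{enumerate}
\end{prop}

Part (b) is a version of the Brezis--Merle inequality. Part (c) is the quantitative form of the argument of \cite{MR}: in our normalization a bubble has mass $1$, and the integrability threshold is $\frac12$. Related integral estimates for exact solutions were used in \cite{Mal1}.

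By \eqref{green} and \eqref{fw} we have $\log f_k=U_k+\phi_k$, where
\[
U_k(z):=2n\int_M\log\frac1{d(z,y)}f_k(y)\,dy,\qquad\phi_k:=w_k+\psi+Rf_k+c_k,
\]
and $c_k\in\R$. The next lemma contains all that we need to know about $\phi_k$.

\begin{lem}\label{vmo}
For $p\ge1$, let $\omega_p(r)$ be the supremum of $\fint_Be^{p|\phi_k-(\phi_k)_B|}$ over all $k$ and all balls $B$ of radius at most $r$. Then $\omega_p(r_*)<\infty$ and $\omega_p(r)\to1$ as $r\to0$. Moreover,
\begin{equation}\label{drift}
|(\phi_k)_{B_s(x)}-(\phi_k)_{B_r(x)}|\le\frac12\log\frac sr+C\qquad\mbox{for }r\le s\le r_*.
\end{equation}
\end{lem}
\begin{proof}
The functions $\psi+Rf_k$ are uniformly bounded and equicontinuous, so for the first two claims it suffices to consider $w_k$. Since $\nabla w_k$ converges in $L^n$, there is $\varepsilon(r)\to0$ such that $\|\nabla w_k\|_{L^n(B)}\le\varepsilon(r)$ for all $k$ and all balls of radius at most $r$. For small $r$ the Poincar\'e--Trudinger inequality gives
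\[
\fint_Be^{c|w_k-(w_k)_B|/\varepsilon(r)}\le C.
\]
If $p\,\varepsilon(r)\le c$, H\"older's inequality yields $\fint_Be^{p|w_k-(w_k)_B|}\le C^{p\varepsilon(r)/c}$, which tends to $1$. For radii bounded below we use the bound on $e^{|w_k|}$ in $L^p(M)$.

If $r\le s\le2r$, the left-hand side of \eqref{drift} is at most $C\log\omega_1(s)$. This is less than $\frac12\log2$ when $s$ is below a fixed radius $r_1$. Only a bounded number of doublings separate $r_1$ from $r_*$, so \eqref{drift} follows by iteration.
\end{proof}

\begin{proof}[Proof of Proposition \ref{balls}]
Let $B=B_r(x)$ and
\[
U_k(x,r):=2n\int_M\log\frac1{r+d(x,y)}f_k(y)\,dy.
\]
For $z\in B$ the quotient $(r+d(x,y))/d(z,y)$ is at least $1$. It is at most $3$ if $y\notin B_{2r}(x)$, and at most $3r/d(z,y)$ otherwise. Therefore
\begin{equation}\label{pot}
0\le U_k(z)-U_k(x,r)\le C+2n\int_{B_{2r}(x)}\log\frac{3r}{d(z,y)}f_k(y)\,dy.
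\end{equation}
Averaging in $z$ and using Lemma \ref{vmo}, we obtain
\begin{equation}\label{mean}
\fint_B|\log f_k-U_k(x,r)-(\phi_k)_B|\le C,\qquad|\ell_k(B)-U_k(x,r)-(\phi_k)_B|\le C.
\end{equation}
Thus $\fint_B|\log f_k-\ell_k(B)|\le C$ for every ball, which implies (a).

For (b), let $\theta:=\int_{B_{2r}(x)}f_k$, so that $8n\theta\le n/2$. By \eqref{pot} and Jensen's inequality,
\[
e^{4(U_k(z)-U_k(x,r))}\le C\int_{B_{2r}(x)}\Big(\frac{3r}{d(z,y)}\Big)^{n/2}\frac{f_k(y)}\theta\,dy.
\]
The average over $B$ of the right-hand side is bounded. We conclude by the Cauchy--Schwarz inequality, Lemma \ref{vmo} with $p=4$, and \eqref{mean}.

For $s\le r$, part (c) follows from \eqref{jensen}. For $s>r$, the integrand below is nonnegative, and keeping only the contribution of $B_r(x)$ we get
\[
U_k(x,r)-U_k(x,s)=2n\int_M\log\frac{s+d(x,y)}{r+d(x,y)}f_k(y)\,dy\ge\frac{7n}4\log\frac s{2r}.
\]
By \eqref{mean} and \eqref{drift},
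\[
\ell_k(B_s(x))\le\ell_k(B_r(x))-\Big(\frac{7n}4-\frac12\Big)\log\frac sr+C.
\]
Since $\frac{7n}4-\frac12\ge n+1$ for $n\ge2$, \eqref{jensen} gives (c).
\end{proof}

\section{Blow-up analysis of Palais--Smale sequences}\label{S3}

In this section we show that an unbounded sequence of densities splits into finitely many bubbles, with nothing left over.

\begin{defn}\label{bub}
Let $x_k\in M$, $\mu_k\to0^+$ and $t_k:=1+d(x_k,\cdot)/\mu_k$. A sequence of functions $g_k\ge0$ on $M$ is a \emph{bubble at $(x_k,\mu_k)$} if
\[
\mu_k^n\,g_k(\exp_{x_k}(\mu_k\,\cdot))\to b\ \mbox{ in }L^2_{loc}(\R^n)
\qquad\mbox{and}\qquad\int_M\mu_k^n\,t_k^{n+1}g_k^2\le C.
\]
\end{defn}

For example, $b_{x_k,\mu_k}$ is a bubble, since $b_{x_k,\mu_k}\le C\mu_k^{-n}t_k^{-2n}$. By the Cauchy--Schwarz inequality, every bubble satisfies
\begin{equation}\label{tail}
\lim_{L\to\infty}\ \sup_k\int_{\{t_k>L\}}(1+\log t_k)\,g_k=0,
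\end{equation}
and in particular $\int_Mg_k\to1$.

\begin{prop}\label{split}
Suppose $\|f_k\|_{L^2}\to\infty$. Then, along a subsequence, there are $N\in\N$ and pairs $(x_{k,i},\mu_{k,i})$, $1\le i\le N$, satisfying \eqref{sep}, such that $f_k=\sum_ig_{k,i}$ with $(g_{k,i})_k$ a bubble at $(x_{k,i},\mu_{k,i})$. In particular, $\tau=N$.
\end{prop}

Assume $\|f_k\|_{L^2}\to\infty$. By Proposition \ref{balls}(b) and \eqref{jensen}, we have $\tau>\frac1{16}$. Since $f_k$ need not be a bounded function, we cannot rescale at maximum points. We use instead the radius $\varrho_k(x)>0$ defined by
\[
\int_{B_{\varrho_k(x)}(x)}f_k=\frac1{16}.
\]
The function $\varrho_k$ is $1$-Lipschitz, and $\min_M\varrho_k\to0$, again by Proposition \ref{balls}(b) and \eqref{jensen}.

\subsection{The limit profile}
We need the classification theorem of Chen and Li \cite{CL} for $n=2$, Lin \cite{L} for $n=4$, and Wei and Xu \cite{WX} and Martinazzi \cite[Theorems 1 and 2]{Ma1} in general. We state it in integral form.

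\begin{lem}\label{class}
Let $F\in L^1(\R^n)$ be continuous and positive, and suppose that
\[
\log F(z)=2n\int_{\R^n}\log\frac{|y|}{|z-y|}F(y)\,dy+\mathrm{const}.
\]
Then $F(z)=a^{-n}b((z-z_0)/a)$ for some $a>0$ and $z_0\in\R^n$.
\end{lem}

Indeed, $\zeta:=\frac1n\log(|\mathbb S^n|F)$ is a smooth solution of $(-\Delta)^m\zeta=(n-1)!\,e^{n\zeta}$ with finite volume, and its polynomial part in the sense of \cite{Ma1} is constant.

\begin{lem}\label{profile}
Let $x_k\in M$ be such that $r_k:=\varrho_k(x_k)\to0$ and
\begin{equation}\label{locmin}
\liminf_{k\to\infty}\ \inf_{B_{Lr_k}(x_k)}\frac{\varrho_k}{r_k}\ge1\qquad\mbox{for every }L>0.
\end{equation}
Then there is $a>0$ such that, along a subsequence and with $\mu_k:=ar_k$, we have $\mu_k^nf_k(\exp_{x_k}(\mu_k\,\cdot))\to b$ in $L^2_{loc}(\R^n)$.
\end{lem}
\begin{proof}
Put $\pi_k(z):=\exp_{x_k}(r_kz)$ and $F_k:=r_k^n\,f_k\circ\pi_k$. By \eqref{locmin}, Proposition \ref{balls}(b) applies to the balls $B_{r_k/4}(\pi_k(z))$ for bounded $z$ and large $k$. Together with \eqref{jensen}, it bounds $F_k$ in $L^2_{loc}$. Let $F\ge0$ be a weak limit. Then $\int_{\R^n}F\le\tau$ and
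\begin{equation}\label{centre}
\int_{B_1(z)}F\le\frac1{16}=\int_{B_1(0)}F\qquad\mbox{for all }z\in\R^n.
\end{equation}
We claim that, locally uniformly in $z$,
\[
U_k(\pi_k(z))-U_k(x_k)=2n\int_M\log\frac{d(x_k,y)}{d(\pi_k(z),y)}f_k(y)\,dy
\]
converges to the continuous function $U(z):=2n\int_{\R^n}\log\frac{|y|}{|z-y|}F(y)\,dy$. Let $L>2|z|$. The regions $\{d(x_k,y)>Lr_k\}$ and $\{|y|>L\}$ contribute at most $C|z|/L$ to the two integrals. On $B_L(0)$ we have $d(\pi_k(z),\pi_k(y))=(1+o(1))r_k|z-y|$ uniformly. Moreover the functions $\log|z-\cdot|$, $|z|\le L$, form a compact subset of $L^2(B_L(0))$. The claim therefore follows from the weak convergence of $F_k$.

By Lemma \ref{vmo} and the inequality $(e^s-1)^2\le e^{2|s|}-1$,
\[
\exp\big(\phi_k\circ\pi_k-(\phi_k)_{B_{r_k}(x_k)}\big)\to1\quad\mbox{in }L^2_{loc}(\R^n).
\]
Hence there are constants $A_k>0$ with $F_k/A_k\to e^U$ in $L^2_{loc}$. Since $\int_{B_1(0)}F_k\to\frac1{16}$, the $A_k$ converge to some $A>0$. Thus $F_k\to F=Ae^U$ strongly in $L^2_{loc}$, and Lemma \ref{class} applies. Finally, $b$ is strictly radially decreasing, so \eqref{centre} forces $z_0=0$.
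\end{proof}

\subsection{No mass outside the bubbles}

\begin{proof}[Proof of Proposition \ref{split}]
We first select the centres, by a scheme modelled on \cite{DR,RW}. Let $x_{k,1}$ be a minimum point of $\varrho_k$, so that \eqref{locmin} holds. Suppose that $x_{k,1},\dots,x_{k,j}$ satisfy the hypotheses of Lemma \ref{profile}, and that \eqref{sep} holds with the scales $\mu_{k,i}$ given by that lemma. Set $D_k:=\min_{i\le j}d(x_{k,i},\cdot)$. If $\max_MD_k/\varrho_k$ is bounded, we stop.

Otherwise we pass to a subsequence along which this maximum tends to infinity, and let $y_k$ be a point where it is attained. Then $\varrho_k(y_k)\to0$. On $B_{L\varrho_k(y_k)}(y_k)$ we have
\[
\frac{\varrho_k}{\varrho_k(y_k)}\ge\frac{D_k}{D_k(y_k)}\ge1-\frac{L\varrho_k(y_k)}{D_k(y_k)}\to1,
\]
so $y_k$ satisfies \eqref{locmin}. For $i\le j$ we have $d(y_k,x_{k,i})/\varrho_k(y_k)\to\infty$. Also $d(y_k,x_{k,i})/\mu_{k,i}\to\infty$. Indeed, if this quotient were bounded along a subsequence, then \eqref{locmin} at $x_{k,i}$ would give $\varrho_k(y_k)\ge c\mu_{k,i}$, contradicting the previous limit. So we can take $x_{k,j+1}:=y_k$.

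By \eqref{sep} and Lemma \ref{profile}, the number of centres cannot exceed $\tau$. The process therefore stops with some $N$, and then $D_k\le C\varrho_k$ on $M$.

Partition $M$ into Borel sets $\Omega_{k,i}$ on which $x_{k,i}$ is a nearest centre, and let $g_{k,i}:=f_k\mathbf 1_{\Omega_{k,i}}$. The local convergence in Definition \ref{bub} follows from \eqref{sep} and Lemma \ref{profile}. To prove the weighted bound, fix $i$ and write $x=x_{k,i}$, $\mu=\mu_{k,i}$, $t=1+d(x,\cdot)/\mu$. For $y\in\Omega_{k,i}$ we have $d(x,y)\le C\varrho_k(y)$, and then also $\varrho_k(x)\le\varrho_k(y)+d(x,y)\le C\varrho_k(y)$. Hence, for some $c_0\in(0,1)$,
\begin{equation}\label{radius}
\varrho_k\ge2c_0\,\mu\,t\quad\mbox{on }\Omega_{k,i}.
\end{equation}
For an integer $j\ge0$ let $S_j:=\Omega_{k,i}\cap\{2^j\le t<2^{j+1}\}$ and $s:=2^j\mu$. If $S_j\ne\emptyset$, then $4s\le r_*$, and $S_j$ is covered by a bounded number of balls $B'\subset B_{4s}(x)$ of radius $c_0s$ with centres in $S_j$. By \eqref{radius}, Proposition \ref{balls}(b) applies to each $B'$. By Lemma \ref{profile}, there is a fixed $L_0$ with $\int_{B_{L_0\mu}(x)}f_k\ge\frac78$ for large $k$. Using parts (b), (a) and (c) of Proposition \ref{balls} in this order, we get
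\[
\fint_{B'}f_k^2\le Ce^{2\ell_k(B')}\le Ce^{2\ell_k(B_{4s}(x))}\le C\mu^2s^{-2n-2}.
\]
It follows that $\int_{S_j}\mu^nt^{n+1}f_k^2\le C2^{-j}$. Summing over $j$ shows that $(g_{k,i})_k$ is a bubble. Finally, $\tau=\sum_i\int_Mg_{k,i}\to N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Here $\tau\notin\N$. If $\tau>0$, Proposition \ref{split} shows that $(f_k)_k$ is bounded in $L^2$. In all cases we conclude by Lemma \ref{easy}.
\end{proof}

\begin{lem}\label{close}
Let $(g_k)_k$ and $(\tilde g_k)_k$ be bubbles at $(x_k,\mu_k)$ with $\int_Mg_k=\int_M\tilde g_k$ for all $k$. Then $K(g_k-\tilde g_k)\to0$ in $H^m(M)$.
\end{lem}
\begin{proof}
Let $\|\xi\|_{H^m}\le1$, and let $\xi_k$ be the average of $\xi$ on $B_{\mu_k}(x_k)$. By Poincar\'e's inequality and the embedding $H^m\subset W^{1,n}$, we have $\fint_B|\xi-\xi_B|^2\le C$ for all balls. So the average of $|\xi-\xi_k|^2$ on $B_{2^j\mu_k}(x_k)$ is at most $C(1+j)^2$, and
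\[
\int_M\mu_k^{-n}t_k^{-n-1/2}|\xi-\xi_k|^2\le C.
\]
Since the masses are equal,
\[
\Big|\int_M(g_k-\tilde g_k)\xi\Big|^2=\Big|\int_M(g_k-\tilde g_k)(\xi-\xi_k)\Big|^2\le C\int_M\mu_k^nt_k^{n+1/2}(g_k-\tilde g_k)^2.
\]
In the last integral, the part over $\{t_k\le L\}$ tends to zero and the rest is at most $CL^{-1/2}$. Thus $g_k-\tilde g_k\to0$ in $H^{-m}$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decomp}]
By Lemma \ref{easy}, $\|f_k\|_{L^2}\to\infty$, so Proposition \ref{split} applies. Put $\tau_{k,i}:=\int_Mg_{k,i}$. Since $w_k\to0$, Lemma \ref{close} gives
\[
v_k=Kf_k+w_k=\sum_i\tau_{k,i}Kb_{x_{k,i},\mu_{k,i}}+o(1)\quad\mbox{in }H^m(M).
\]
It remains to recall that $u_k=v_k/n-GQ$ and $K=n\Lambda G$.
\end{proof}

\section{An extension to singular Toda systems}\label{S4}

In this section $M$ is a surface of unit area and $P=-\Delta$. Let $A=(a_{ij})$ be the Cartan matrix of a complex simple Lie algebra of rank $l\ge1$. We consider
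\begin{equation}\label{T}
-\Delta u_i=\sum_{j=1}^la_{ij}\rho_j\Big(\frac{h_je^{u_j}}{\int_Mh_je^{u_j}}-1\Big),\qquad\rho_j>0.
\end{equation}
The weights $h_i$ are smooth and positive outside a finite set $S$. In an isothermal coordinate $z$ centred at $p\in S$, each $h_i$ equals $|z|^{2\gamma_{p,i}}$ times a smooth positive function, with $\gamma_{p,i}>-1$. We set $\gamma_p:=0\in\R^l$ for $p\notin S$. The case $A=(2)$ is the singular mean field equation.

Let $(a^{ij}):=A^{-1}$, and choose $\epsilon_i>0$ such that $(\epsilon_ia^{ij})$ is symmetric and positive definite. The functional of \eqref{T} is
\[
J_\rho(u):=\frac12\sum_{i,j}\epsilon_ia^{ij}\int_M\nabla u_i\cdot\nabla u_j-\sum_i\epsilon_i\rho_i\log\int_Mh_ie^{u_i},\qquad u\in X^l.
\]
Its variational theory also relies on the monotonicity trick, see \cite{BJMR}. For exact solutions we refer to \cite{LWYZ,Ni} on local masses, and to \cite{LLWYZ} on the degree of the $SU(3)$ system.

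The Weyl group $W$ is the finite group generated by the reflections $\xi\mapsto\xi-(A\xi)_ie_i$ of $\R^l$. Put $\eta_p:=A^{-1}\gamma_p$ and
\[
\Sigma:=\Z^l+\Big\{\sum_{p\in S}(\eta_p-s_p\eta_p):s_p\in W\Big\},\qquad\Gamma_i:=\{4\pi\sigma_i:\sigma\in\Sigma\}.
\]
Each $\Gamma_i$ is a finite union of translates of $4\pi\Z$. It equals $4\pi\Z$ if all the $\gamma_p$ lie in $\Z^l$.

\begin{thm}\label{toda}
If $\rho_i\notin\Gamma_i$ for every $i$, then $J_\rho$ satisfies $(PS)_c$ for every $c\in\R$.
\end{thm}

Proposition \ref{balls}(c) is not available here, because $A$ may have negative entries and $h_i$ may vanish. We use instead the classical flat connection of the Toda system. Monodromy was used in \cite{LWYZ} to compute the masses of entire solutions. We observe that an approximate solution gives a connection whose curvature is small in $L^1$, and that this suffices.

We recall some standard facts, see \cite[Chapters IV and V]{BtD}. There is a compact simply connected group $\mathcal G$ of unitary matrices whose complexified Lie algebra has generators $E_j$, $E_j^*$ and commuting $H_j=H_j^*$ such that, with $H(\xi):=\sum_j\xi_jH_j$,
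\[
[H(\xi),E_j]=(A\xi)_jE_j,\qquad[E_i,E_j^*]=\delta_{ij}H_j.
\]
The map $\mathbf e(\xi):=\exp(2\pi\ii H(\xi))$ sends $\R^l$ onto a maximal torus, with kernel $\Z^l$. Moreover,
\begin{equation}\label{conj}
\mathbf e(\xi)\mbox{ and }\mathbf e(\eta)\mbox{ are conjugate in }\mathcal G\iff\xi\in W\eta+\Z^l.
\end{equation}
We denote by $\operatorname{dist}$ the distance between conjugacy classes in the operator norm, and we write $D_r:=\{|z|<r\}$.

\begin{lem}\label{hol}
Let $\eta\in\R^l$ and $\gamma_j>-1$. Let $F_1,\dots,F_l$ be smooth and positive in $D_1\setminus\{0\}$, with $|z|^{-2\gamma_j}F_j$ bounded. Define
\[
Y_j(z):=2\int_{D_1}\log\frac1{|z-y|}F_j(y)\,dy+2\eta_j\log|z|,\qquad\phi_j:=\log F_j-(AY)_j,
\]
and $\sigma_j(r):=\int_{D_r}F_j$. Then, for $0<r<1$ and with $C$ depending only on $\mathcal G$,
\[
\operatorname{dist}\big(\mathbf e(\eta-\sigma(r)),\mathbf e(\eta)\big)\le C\sum_j\int_{\partial D_r}\sqrt{F_j}+C|\sigma(r)|^{1/2}\|\nabla\phi\|_{L^2(D_r)}.
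\]
\end{lem}
\begin{proof}
Let $q_j:=\sqrt{\pi F_j}$. On the punctured disc consider the form
\[
\alpha:=Z\,dz-Z^*d\bar z,\qquad Z:=\tfrac12H(\partial_zY)+\sum_jq_jE_j,
\]
which takes values in the Lie algebra of $\mathcal G$. Its curvature is $d\alpha+\alpha\wedge\alpha=\Theta\,dz\wedge d\bar z$, where
\begin{align*}
\Theta&=-\partial_zZ^*-\partial_{\bar z}Z-[Z,Z^*]\\
&=-\sum_j\big(\tfrac14\Delta Y_j+q_j^2\big)H_j-\sum_j\big(\partial_{\bar z}q_j-\tfrac12q_j\partial_{\bar z}(AY)_j\big)E_j\\
&\qquad-\sum_j\big(\partial_zq_j-\tfrac12q_j\partial_z(AY)_j\big)E_j^*.
\end{align*}
Since $-\Delta Y_j=4\pi F_j$ and $2\log q_j=(AY)_j+\phi_j+\log\pi$, this reduces to
\begin{equation}\label{curv}
\Theta=-\frac12\sum_jq_j\big(\partial_{\bar z}\phi_j\,E_j+\partial_z\phi_j\,E_j^*\big).
\end{equation}

Write $\alpha=\alpha_r\,dr+\alpha_\theta\,d\theta$, and let $\operatorname{Hol}(r):=\Phi(2\pi)$, where $\Phi'=\Phi\,\alpha_\theta(r,\cdot)$ and $\Phi(0)=\mathrm{Id}$. If $\Psi'=\Psi\beta$ and $\Psi(0)=\mathrm{Id}$ with $\beta$ skew-Hermitian, then differentiating $\Phi\Psi^{-1}$ gives
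\begin{equation}\label{duh}
\|\Phi(2\pi)-\Psi(2\pi)\|\le\int_0^{2\pi}\|\alpha_\theta-\beta\|\,d\theta.
\end{equation}
Take $\beta=\frac\ii2H(r\partial_rY)$, the part of $\alpha_\theta$ which does not involve the $q_j$. Its values commute, and its integral is $2\pi\ii H(\eta-\sigma(r))$ by the divergence theorem. Hence
\begin{equation}\label{hol1}
\|\operatorname{Hol}(r)-\mathbf e(\eta-\sigma(r))\|\le C\sum_j\int_{\partial D_r}\sqrt{F_j}.
\end{equation}
Since $\gamma_j>-1$, this shows in particular that $\operatorname{Hol}(s)\to\mathbf e(\eta)$ as $s\to0$.

Next, solve $\partial_rT=T\alpha_r$ with $T=\mathrm{Id}$ on one circle, and set $\tilde\alpha:=T\alpha T^{-1}-dT\,T^{-1}$. This change of gauge conjugates holonomies and curvature by elements of $\mathcal G$. As $\tilde\alpha_r=0$, the curvature of $\tilde\alpha$ is $\partial_r\tilde\alpha_\theta\,dr\wedge d\theta$. Applying \eqref{duh} to $\tilde\alpha_\theta(r,\cdot)$ and $\tilde\alpha_\theta(s,\cdot)$, and then using \eqref{curv}, we find for $s<r$
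\[
\operatorname{dist}(\operatorname{Hol}(r),\operatorname{Hol}(s))\le C\int_{D_r\setminus D_s}\|\Theta\|\le C|\sigma(r)|^{1/2}\|\nabla\phi\|_{L^2(D_r)}.
\]
We let $s\to0$ and use \eqref{hol1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{toda}]
Let $(u_k)_k$ be a Palais--Smale sequence. Since $J_\rho$ is of class $C^1$, we may assume by density that each $u_k$ is smooth. Put
\[
f_{k,i}:=\frac{\rho_i}{4\pi}\frac{h_ie^{u_{k,i}}}{\int_Mh_ie^{u_{k,i}}},\qquad w_k:=u_k-4\pi AGf_k.
\]
Then $w_k\to0$ in $H^1$. Along a subsequence, $f_k\rightharpoonup\nu=(\nu_1,\dots,\nu_l)$ as measures. We claim that
\begin{equation}\label{atoms}
\nu(\{p\})\in\eta_p-W\eta_p+\Z^l\qquad\mbox{for every }p\in M.
\end{equation}
Take an isothermal chart centred at $p$ and defined near $\overline{D_1}$. Let $F_{k,j}$ be the density of the measure $f_{k,j}\,dv_g$ in this chart, and apply Lemma \ref{hol} with $\eta=\eta_p$. The functions $4\pi Gf_{k,j}-Y_{k,j}+2\eta_{p,j}\log|z|$ are bounded in $L^1(D_1)$ and have bounded Laplacian there. Since $A\eta_p=\gamma_p$, it follows that $\nabla(\phi_k-w_k)$ is bounded in $L^\infty(D_{1/2})$. So $\|\nabla\phi_k\|_{L^2(D_r)}\le Cr+o(1)$ for $r<\frac12$. By Fubini's theorem and the Cauchy--Schwarz inequality, there is $r_k\in(r/2,r)$ with
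\[
\sum_j\int_{\partial D_{r_k}}\sqrt{F_{k,j}}\le C\sum_j\Big(\int_{D_r\setminus D_{r/2}}F_{k,j}\Big)^{1/2}.
\]
We use Lemma \ref{hol} at radius $r_k$, and let first $k\to\infty$ and then $r\to0$. Since $\nu(\overline{D_r}\setminus\{0\})\to0$, we obtain $\operatorname{dist}(\mathbf e(\eta_p-\nu(\{p\})),\mathbf e(\eta_p))=0$. Now \eqref{conj} gives \eqref{atoms}.

Suppose that $(u_k)_k$ is unbounded in $H^1$. As $J_\rho(u_k)\le C$, there is an index $i$ with $\int_Mh_ie^{u_{k,i}}\to\infty$ along a subsequence. Fix $q>1$ with $h_i\in L^q$, and let $q'$ be its conjugate exponent. Jensen's inequality, used as in Proposition \ref{balls}(b), gives $\varepsilon_1>0$ with the following property: if $\sum_j\nu_j(\{x\})<\varepsilon_1$, then $e^{4\pi(AGf_k)_i}$ is bounded in $L^{2q'}$ near $x$. The same bound holds for $e^{w_{k,i}}$. So $h_ie^{u_{k,i}}$ is bounded in $L^1$ near $x$, and $\nu_i$ vanishes there. Thus $\nu_i$ is supported in a finite set $S'\supset S$. By \eqref{atoms}, $\rho_i=4\pi\sum_{p\in S'}\nu_i(\{p\})\in\Gamma_i$, a contradiction.

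Therefore $(u_k)_k$ is bounded in $H^1$. By Trudinger's inequality, $(f_k)_k$ is bounded in $L^s$ for some $s>1$. Hence $(Gf_k)_k$ is precompact in $H^1$, and so is $(u_k)_k$.
\end{proof}

\section{Existence results}\label{S5}

Djadli \cite{Dj} proved that, on a closed orientable surface, \eqref{MF} has a solution for every smooth positive weight and every $\rho>8\pi$ with $\rho\notin8\pi\N$. For $\rho<8\pi$ the same follows by minimization from the Trudinger--Moser inequality.

\begin{proof}[Proof of Theorem \ref{existence}]
Let $I$ be defined with $P=-\Delta$ and $Q=\kappa/|M|$. Then \eqref{rough} reads $I'(u)=Q-T$, so its solution set is compact by Theorem \ref{main}.

Choose smooth $T_k\to T$ in $H^{-1}$ with $\int_MT_k=\kappa$. The substitution $v=2(u+GT_k)$ turns \eqref{rough} with datum $T_k$ into \eqref{MF}, with $\rho=2\kappa$ and weight $he^{-2GT_k}$. Hence there are $u_k\in X$ with $I'(u_k)=Q-T_k$. By Theorem \ref{main} a subsequence converges, and its limit solves \eqref{rough}.
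\end{proof}

\section{Counterexamples at the resonant values}\label{S6}

We return to the setting of Sections \ref{S2} and \ref{S3}, with $\tau=N\in\N$, and prove Theorem \ref{levels}. The levels are computed by means of the usual free energy
\[
\E(f):=\int_Mf\log f-\int_M\psi f-\frac12\int_Mf\,Kf.
\]
By \eqref{fw} we have
\begin{gather*}
\tau\log\int_Me^{\psi+v}=\tau\log\tau+\int_Mf(\psi+v-\log f),\\
\frac{\langle Pv,v\rangle}{2n\Lambda}-\int_Mfv=\frac{\langle Pw,w\rangle}{2n\Lambda}-\frac12\int_Mf\,Kf,
\end{gather*}
and therefore
\begin{equation}\label{dual}
J(v)=\E(f)-\tau\log\tau+\frac{\langle Pw,w\rangle}{2n\Lambda}.
\end{equation}

\begin{lem}\label{energy}
Let $(g_k)_k$ be a bubble at $(x_k,\mu_k)$, with $x_k\to x$ and $\tau_k:=\int_Mg_k$. Then
\[
\E(g_k)=\F(x)+n\tau_k(\tau_k-1)\log\mu_k+o(1).
\]
\end{lem}
\begin{proof}
Since $g_k\rightharpoonup\delta_x$ and $\psi$, $R$ are continuous, \eqref{green} gives
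\begin{align*}
\E(g_k)={}&\int_Mg_k\log(\mu_k^ng_k)+n\iint\log\frac{d(y,y')}{\mu_k}\,g_k(y)g_k(y')\,dy\,dy'\\
&+n\tau_k(\tau_k-1)\log\mu_k-\psi(x)-\tfrac12R(x,x)+o(1).
\end{align*}
We must show that the first line tends to $\E_0$. Restricted to $\{t_k\le L\}$, both integrals pass to the limit by $L^2_{loc}$ convergence. It remains to bound the tails uniformly in $k$.

For the first integral, use $|s\log s|\le C(s^2+s^{1-\delta})$ with $0<\delta<\frac1{2n+1}$. By H\"older's inequality and Definition \ref{bub}, the part over $\{t_k>L\}$ is at most
\[
CL^{-n-1}+C\Big(\int_{\{t_k>L\}}\mu_k^{-n}\,t_k^{-(n+1)\frac{1-\delta}{1+\delta}}\Big)^{\frac{1+\delta}2}.
\]
This is small for large $L$, because $(n+1)\frac{1-\delta}{1+\delta}>n$. For the second integral, note that
\[
\Big|\log\frac{d(y,y')}{\mu_k}\Big|\le\log t_k(y)+\log t_k(y')+\log^+\frac{\mu_k}{d(y,y')}.
\]
By the Cauchy--Schwarz inequality and Definition \ref{bub}, the integral of the right-hand side against $g_k(y')\,dy'$ is at most $C(1+\log t_k(y))$. We conclude by \eqref{tail} and symmetry.
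\end{proof}

\begin{lem}\label{construct}
Let $x_1,\dots,x_N\in M$ be distinct and let $s\ge0$, with $s=0$ if $N=1$. There is a sequence $(v_k)_k\subset X$ without convergent subsequences such that $J'(v_k)\to0$ and
\begin{equation}\label{level}
J(v_k)\to\sum_i\F(x_i)-\sum_{i<j}K(x_i,x_j)-N\log N+s.
\end{equation}
\end{lem}
\begin{proof}
Let $\varepsilon_k:=\sqrt{s/(2k)}$. We take $\tau_{k,1}:=1+\varepsilon_k$, $\tau_{k,2}:=1-\varepsilon_k$ if $N\ge2$, and $\tau_{k,i}:=1$ for $i\ge3$. Define $\mu_{k,i}\to0$ by
\begin{equation}\label{scales}
e^{-k+\beta_i}\mu_{k,i}^{-n(2\tau_{k,i}-1)}=b(0),\qquad\beta_i:=\psi(x_i)+R(x_i,x_i)+\sum_{j\ne i}K(x_i,x_j),
\end{equation}
and set $v_k^0:=\sum_i\tau_{k,i}Kb_{x_i,\mu_{k,i}}$. By Proposition A in the Appendix, uniformly on $M$,
\[
e^{-k+\psi+v_k^0}=(1+o(1))\,e^{-k+\psi}\prod_j\big(\mu_{k,j}^2+d(x_j,\cdot)^2\big)^{-n\tau_{k,j}}e^{R(x_j,\cdot)}.
\]
Partition $M$ into Borel sets $\Omega_i$ on which $x_i$ is a nearest point. By \eqref{scales}, on $\Omega_i$ we have
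\begin{equation}\label{upper}
e^{-k+\psi+v_k^0}\le C\mu_{k,i}^{-n}\big(1+d(x_i,\cdot)/\mu_{k,i}\big)^{-2n\tau_{k,i}},
\end{equation}
and the rescalings of this function at $(x_i,\mu_{k,i})$ converge locally uniformly to $b$. So its restriction to $\Omega_i$ is a bubble.

We now adjust the masses. Let $\chi_i\ge0$ be smooth, supported in the interior of $\Omega_i$ and equal to $1$ near $x_i$. For fixed $\theta\in\R$ we have $\int_{\Omega_i}e^{-k+\psi+v_k^0+\theta\chi_i}\to e^\theta$. Hence, for large $k$, there are $\theta_{k,i}\to0$ such that the bubble
\[
g_{k,i}:=e^{-k+\psi+v_k^0+\theta_{k,i}\chi_i}\mathbf 1_{\Omega_i}
\]
has mass exactly $\tau_{k,i}$. Put $v_k:=v_k^0+\sum_i\theta_{k,i}(\chi_i-\fint_M\chi_i)$. Since $\sum_i\tau_{k,i}=N$, the density attached to $v_k$ by \eqref{fw} is $f_k=\sum_ig_{k,i}$. By Lemma \ref{close},
\[
w_k=\sum_iK\big(\tau_{k,i}b_{x_i,\mu_{k,i}}-g_{k,i}\big)+\sum_i\theta_{k,i}\Big(\chi_i-\fint_M\chi_i\Big)\to0\quad\mbox{in }X.
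\]
So $J'(v_k)\to0$. No subsequence of $(v_k)_k$ converges, because $f_k\rightharpoonup\sum_i\delta_{x_i}$.

By \eqref{upper}, $g_{k,j}\to0$ uniformly away from $x_j$. Thus for $i\ne j$ we have $Kg_{k,j}\to K(\cdot,x_j)$ uniformly on $\Omega_i$, and $\int_Mg_{k,i}Kg_{k,j}\to K(x_i,x_j)$. Moreover, \eqref{scales} gives $n\log\mu_{k,i}=(-k+O(1))/(2\tau_{k,i}-1)$, so that
\begin{align*}
\sum_in\tau_{k,i}(\tau_{k,i}-1)\log\mu_{k,i}&=-k\Big(\frac{\varepsilon_k(1+\varepsilon_k)}{1+2\varepsilon_k}-\frac{\varepsilon_k(1-\varepsilon_k)}{1-2\varepsilon_k}\Big)+o(1)\\
&=\frac{2k\varepsilon_k^2}{1-4\varepsilon_k^2}+o(1)\to s.
\end{align*}
Since $\E(f_k)=\sum_i\E(g_{k,i})-\sum_{i<j}\int_Mg_{k,i}Kg_{k,j}$, \eqref{level} follows from \eqref{dual} and Lemma \ref{energy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{levels}]
By Theorem \ref{main} we may assume $\tau=N\in\N$, and by \eqref{IJ} we may work with $J$.

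Let $N=1$, and consider a Palais--Smale sequence without convergent subsequences. By Lemma \ref{easy} and Proposition \ref{split}, along a subsequence $(f_k)_k$ is a single bubble, of mass exactly $1$, whose centres converge to some $x$. Then $J(v_k)\to\F(x)$ by \eqref{dual} and Lemma \ref{energy}. Conversely, every value $\F(x)$ occurs, by Lemma \ref{construct}.

Let $N\ge2$. The limit in \eqref{level} with $s=0$ tends to $-\infty$ as $x_2\to x_1$. Since $s\ge0$ is arbitrary, every real level occurs.
\end{proof}

\section{An open problem}\label{S7}

For problem \eqref{P}, Theorem \ref{levels} gives a complete answer. With singular sources we have not shown that the sets $\Gamma_i$ in Theorem \ref{toda} are optimal. For $A=(2)$ and $\gamma_p>0$, Bartolucci and Tarantello \cite{BT} proved that exact solutions are compact unless
\[
\rho=4\pi\Big(j+\sum_{p\in S'}(1+\gamma_p)\Big)\qquad\mbox{for some }S'\subset S\mbox{ and some integer }j\ge0.
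\]
Our set $\Gamma_1$ also allows negative $j$. When the $\gamma_p$ are not all integers, this may add finitely many positive values of $\rho$. We leave open whether the Palais--Smale condition holds at these values.

\section*{Appendix A: The Green potential of a bubble}

\begin{propA}
Let $x\in M$. As $\mu\to0$, uniformly for $y\in M$,
\[
Kb_{x,\mu}(y)=-n\log\big(\mu^2+d(x,y)^2\big)+R(x,y)+o(1).
\]
\end{propA}
\begin{proof}
We use the identity
\[
\int_{\R^n}\log|z-y|\,b(y)\,dy=\frac12\log(1+|z|^2).
\]
The difference of its two sides is constant, by stereographic projection and the rotation invariance of the mean of the logarithm of the chordal distance. It vanishes at $z=0$, since $b(y)\,dy$ is invariant under inversion.

Clearly $Rb_{x,\mu}\to R(x,\cdot)$ uniformly. With $\delta:=d(x,y)$, it remains to show that
\[
\mathcal T(y):=\int_M\log\frac{d(y,y')}{\sqrt{\mu^2+\delta^2}}\,b_{x,\mu}(y')\,dy'\to0\quad\mbox{uniformly}.
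\]
Fix $L\ge4$, and recall that $b_{x,\mu}\le C\mu^n(\mu+d(x,\cdot))^{-2n}$. On $\{\delta\le L\mu\}$, rescaling and the identity above give $\mathcal T\to0$ uniformly. If $\delta>L\mu$, we split the integral into three parts.
\begin{itemize}
\item Where $d(x,y')\le\delta/\sqrt L$, the logarithm is $O(L^{-1/2})$.
\item Where $\delta/\sqrt L<d(x,y')\le\delta/2$, the logarithm is bounded, and the mass is at most $C(\mu\sqrt L/\delta)^n\le CL^{-n/2}$.
\item The remaining part is at most
\[
C\mu^n\int_{\{d(x,y')>\delta/2\}}\frac{1+|\log(d(y,y')/\delta)|}{d(x,y')^{2n}}\,dy'\le C(\mu/\delta)^n\le CL^{-n}.
\]
\end{itemize}
Thus $|\mathcal T|\le CL^{-1/2}$ on $\{\delta>L\mu\}$. Since $L$ is arbitrary, the proof is complete.
\end{proof}

\end{document}
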